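\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Capa}{cap}

\title[The tower algorithm on the sphere]{The tower algorithm on the sphere.\\ Convergence without critical finiteness.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Milnor asked when Thurston's iteration converges for a branched covering of the sphere with infinite critical orbits. We prove that it converges for every covering which is topologically conjugate, or monotonically semiconjugate, to a topological Collet--Eckmann rational map with Julia set the sphere, apart from Latt\`es maps of type $(2,2,2,2)$. The covering need not have any regularity, and its critical orbits may be dense. If the semiconjugacy is conformal near the attracting cycles, the same holds for Collet--Eckmann maps with a Fatou set, and for non-renormalizable quadratic polynomials with repelling fixed points. It follows that the spider algorithm converges for all angles outside a set of Hausdorff dimension zero.
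\end{abstract}

\maketitle

\section{Introduction}

Given a branched covering $f$ of the sphere, one would like to know whether some conformal structure makes $f$ holomorphic, and to have a procedure which finds that structure. For postcritically finite coverings, both are provided by Thurston's theorem \cite{DH}. The procedure is to pull back an arbitrary structure repeatedly, and it works because pulling back contracts a finite dimensional Teichm\"uller space.

Milnor \cite{Mil} pointed out that this procedure can be run on any covering, whatever its critical orbits, and asked when it converges. His main example was the mating of two polynomials. Tiozzo \cite{Ti} studied this \emph{tower algorithm} on the interval, with maps of constant slope in the role of rational maps, and proved convergence for unimodal maps of entropy greater than $\frac12\log 2$. Here we address the original question on the sphere.

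\subsection{The iteration}

Fix three \emph{base points} in $\CC$, and let $f:\CC\to\CC$ be a branched covering of degree $d\ge2$. All coverings and homeomorphisms preserve orientation.

\smallskip
\textbf{Step 1.} By uniformization, $f$ factors uniquely as $f=g\circ h$, where $g$ is a rational map and $h$ is a homeomorphism fixing the base points.

\smallskip
\textbf{Step 2.} Reverse the order of the factors, and set $\Theta(f):=h\circ g$.

\smallskip
\textbf{Step 3.} Iterate. Write $f_n:=\Theta^n(f)=g_n\circ h_n$ and $H_n:=h_{n-1}\circ\dots\circ h_0$, with $H_0:=\id$. Then
$$f_n\circ H_n=H_n\circ f,\qquad g_n\circ H_{n+1}=H_n\circ f.$$

\subsection{Models}

We call a continuous map $\pi:\CC\to\CC$ \emph{monotone} if it has degree one and connected fibers. It is \emph{conformal over} an open set $V$ if $\pi:\pi^{-1}(V)\to V$ is a conformal isomorphism.

\begin{definition}
Let $R$ be a rational map whose Fatou set is a union of attracting basins. We say that $R$ is a \emph{model} for $f$ if there is a monotone map $\pi$ with $\pi\circ f=R\circ\pi$ which is conformal over a neighborhood of the attracting cycles of $R$.
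\end{definition}

If the Julia set $J$ of $R$ is the sphere, the last condition is empty, and $R$ is a model for each of its topological conjugates. Non-injective maps $\pi$ arise for formal matings. We always choose base points with distinct images under $\pi$. After conjugating $R$ by a M\"obius map, we may then assume that $\pi$ fixes them.

We consider two classes of models.

\begin{enumerate}
\item A rational map is \emph{topological Collet--Eckmann} (TCE) if there are $r_0>0$ and $\lambda>1$ such that, for all $y\in J$ and $n\geq 1$, every component of $R^{-n}(B(y,r_0))$ has diameter at most $\lambda^{-n}$. Equivalent definitions are given in \cite{PRS}. The Fatou set of such a map is a union of attracting basins. The class contains the Collet--Eckmann maps, and those with $J=\CC$ already have positive Lebesgue measure in every degree \cite{As}.

\item A \emph{Yoccoz polynomial} is a quadratic polynomial with connected Julia set which is not renormalizable and has both fixed points repelling. There is no restriction on how fast its critical point recurs.
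\end{enumerate}

A rational map is \emph{of type $(2,2,2,2)$} if it is postcritically finite and its orbifold has this signature.

\subsection{Convergence}

Milnor's problem is the following.

\smallskip
\noindent\textbf{Problem} (\cite{Mil}). When do the rational maps $g_n$ converge uniformly? When, and on which set, do the conjugacies $H_n$ converge uniformly?

\smallskip
We show (Theorems \ref{T:tce} and \ref{T:yoccoz}) that \emph{if $f$ has a model $R$ in either class, and $R$ is not of type $(2,2,2,2)$, then $g_n\to R$ and $H_n\to\pi$ uniformly on the whole sphere}. The exception is necessary (Section \ref{S:examples}).

For coverings which satisfy a topological form of the Collet--Eckmann condition, we obtain a criterion which does not presuppose a model: the algorithm converges as soon as it stays bounded, and it does so exactly when $f$ is conjugate to a rational map (Theorem \ref{T:criterion}). We also treat formal matings (Corollary \ref{C:mating}) and spiders with infinitely many legs (see the Appendix).

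Convergence on the sphere was known for postcritically finite coverings \cite{DH}, including formal matings whose postcritical points collide \cite{Ju}, and for subhyperbolic coverings \cite{CT}, \cite{ZJ}. It was also known for certain quasiregular coverings with non-recurrent critical points \cite{RL} or with a Markov structure \cite{SW}. As far as we know, there was no result for merely continuous coverings with recurrent critical points in the Julia set.

Such a covering may be at infinite Teichm\"uller distance from its model, so the contraction principle is of no use. We use Dirichlet energy instead. A partition of unity for the initial structure pulls back to one for the $n$-th structure, and the energy of each piece is multiplied by the local degree. The main estimate (Proposition \ref{P:square}) says that these degrees are bounded in $L^2$.

We do not treat all models. A rational map is a fixed point of $\Theta$, so convergence to $R$ implies that $R$ is topologically rigid. For TCE maps this recovers the rigidity theorem of Przytycki and Rohde \cite{PR}, but in general rigidity is a well-known open problem.

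\section{Towers over a rational map}

Throughout, $R$ is a rational map of degree $d\geq 2$ with Julia set $J$, whose Fatou set $F$ is a union of attracting basins. Distances, discs $B(y,r)$ and areas $|U|$ are spherical, and $C$ denotes constants which may change from line to line.

A \emph{pullback of depth $n$} of a domain $B$ is a component $W$ of $R^{-n}(B)$. We write $\deg W$ for the degree of $R^n:W\to B$. For $k\le n$, the set $W_k:=R^{n-k}(W)$ is a pullback of depth $k$.

\begin{definition}
A \emph{tower} over $R$ is a sequence of rational maps $g_n$ and of monotone maps $\pi_n$ fixing the base points, such that
$$\pi_n\circ g_n=R\circ\pi_{n+1}\qquad\text{for all }n\ge0,$$
and such that $\pi_0$ is conformal over a neighborhood $V$ of the attracting cycles. The tower \emph{converges} if $\pi_n\to\id$ uniformly.
\end{definition}

We may assume that $R(V)\subset V\subset F$, so that the sets $R^{-n}(V)$ increase to $F$. In a convergent tower, $g_n\to R$ uniformly.

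If $R$ is a model for $f$, then the maps $g_n$ and $\pi_n:=\pi\circ H_n^{-1}$ form a tower. We have $\pi_n\circ H_n=\pi$ and $\pi_{n+1}\circ h_n=\pi_n$. So if this tower converges, then uniformly
\begin{equation}\label{E:conclusion}
H_n\to\pi,\qquad h_n\to\id,\qquad g_n\to R,\qquad f_n\to R.
\end{equation}

From now on we fix a tower.

\subsection{Energy and capacity}

Let $E(u):=\int|\nabla u|^2$ be the Dirichlet energy, which is conformally invariant. For disjoint compact sets $A,A'$, let $\Capa(A,A')$ be the infimum of $E(u)$ over Lipschitz functions equal to $1$ near $A$ and to $0$ near $A'$. Set
$$\Capa_n(A,A'):=\Capa(\pi_n^{-1}A,\pi_n^{-1}A').$$
Under a monotone map, preimages of connected sets are connected.

\begin{lemma}\label{L:pull}
Let $G:=g_m\circ\dots\circ g_{m+n-1}$, so that $\pi_m\circ G=R^n\circ\pi_{m+n}$.
\begin{enumerate}
\item Let $W$ be a pullback of depth $n$ of $B$, and let $\chi$ be Lipschitz with compact support in $\pi_m^{-1}(B)$. Let $\chi_W$ be equal to $\chi\circ G$ on $\pi_{m+n}^{-1}(W)$ and to zero elsewhere. Then $\chi_W$ is Lipschitz, and $E(\chi_W)=\deg W\cdot E(\chi)$.
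\item The map $\pi_n$ is conformal over $R^{-n}(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $\pi_{m+n}^{-1}(W)$ are open, connected and disjoint, so they are the components of $G^{-1}(\pi_m^{-1}B)$. The maps $\pi_{m+n}^{-1}(W)\to W$ and $\pi_m^{-1}(B)\to B$ are proper of degree one. Since degrees multiply, $G$ has degree $\deg W$ on $\pi_{m+n}^{-1}(W)$. This gives (1).

For (2), take $m=0$. Over $R^{-n}(V)$, the map $R^n\circ\pi_n=\pi_0\circ G$ is holomorphic and locally non-constant, hence so is the continuous map $\pi_n$. Its fibers are discrete and connected, so it is injective there.
\end{proof}

We use two standard facts about disjoint continua in $\CC$ whose diameters are bounded below. Their capacity is bounded below, and it tends to infinity if their distance tends to zero.

\begin{lemma}\label{L:compact}
Suppose that:
\begin{enumerate}
\item[(a)] $\limsup_n\Capa_n(A,A')<\infty$ for all disjoint compact sets $A,A'$;
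\item[(b)] for every open disc $B$ and every $\epsilon>0$, there is a smaller concentric closed disc $A$ with $\limsup_n\Capa_n(A,\CC\setminus B)<\epsilon$.
\end{enumerate}
Then $(\pi_n)$ is equicontinuous, and each of its limit maps as $n\to\infty$ is a homeomorphism which is conformal over $F$.
\end{lemma}

\begin{proof}
If equicontinuity fails, there are $n_i\to\infty$ and $z_i,z_i'\to z$ such that $\pi_{n_i}(z_i)\to x$ and $\pi_{n_i}(z_i')\to x'\ne x$. Take two base points $a,a'$ different from $z$, labelled so that $x\ne a'$ and $x'\neq a$. Choose disjoint closed Jordan discs $A$ and $A'$ whose interiors contain $\{x,a\}$ and $\{x',a'\}$ respectively. Their preimages under $\pi_{n_i}$ are continua containing $\{z_i,a\}$ and $\{z_i',a'\}$. Hence $\Capa_{n_i}(A,A')\to\infty$, contrary to (a).

Let $\pi_{n_i}\to\pi_\infty$, and suppose that $\pi_\infty(z)=\pi_\infty(z')=x$ with $z\neq z'$. Take a disc $B$ centered at $x$ which omits two base points. For any smaller concentric disc $A$ and large $i$, the continuum $\pi_{n_i}^{-1}(A)$ contains $z$ and $z'$, while $\pi_{n_i}^{-1}(\CC\setminus B)$ contains two base points. So the capacity has a lower bound independent of $A$, contrary to (b). Thus $\pi_\infty$ is a homeomorphism. It is conformal over $F$ by Lemma \ref{L:pull}(2).
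\end{proof}

\subsection{Shrinking}

We say that $R$ has \emph{shrinking} if, for some $r_0>0$, the diameters of the pullbacks of depth $n$ of the discs $B(y,r_0)$, $y\in J$, tend to zero uniformly as $n\to\infty$. Let $\epsilon(\rho)$ be the supremum of the diameters of all pullbacks of all discs $B(y,\rho)$, $y\in J$. Shrinking implies that $\epsilon(\rho)\to0$ as $\rho\to0$.

The next lemma rests on an observation of Przytycki \cite{Pr} about return times.

\begin{lemma}\label{L:degree}
Suppose that $R$ has shrinking, and let $\rho$ be small. Then every pullback $W$ of $B(y,\rho)$, $y\in J$, is simply connected, and all critical points it contains lie in $J$. If $W$ has depth $n$, then
$$\log\deg W\le C\Big(1+\frac{n}{\log(1/\epsilon(\rho))}\Big),$$
with $C$ independent of $\rho$.
\end{lemma}

\begin{proof}
Write $\epsilon=\epsilon(\rho)$. Each pullback meets $J$ and contains at most one critical value. The first assertion follows, by induction on the depth. Moreover, $R:W_k\to W_{k-1}$ has degree one unless $W_k$ contains a critical point.

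Suppose that $W_k$ and $W_{k+p}$ contain the same critical point $c$, so that $R^p(c)$ is within $\epsilon$ of $c$. On $B(c,2\epsilon)$ we have $\|DR^p\|\le C\epsilon\Lambda^p$, where $\Lambda:=\max\|DR\|>1$. If this bound were at most $1/2$, then $R^p$ would map $B(c,2\epsilon)$ into itself, which is impossible since $c\in J$. Hence $p\ge C^{-1}\log(1/\epsilon)$. This bounds the number of steps of degree greater than one.
\end{proof}

\subsection{Test functions}

Fix $r>0$ and finitely many discs $B_i=B(y_i,r)$, $1\le i\le N$, with $y_i\in J$, which cover $J$. Let $\mathcal W_n$ be the collection of their pullbacks of depth $n$. We write $\widehat B_i:=B(y_i,2r)$. For $W\in\mathcal W_n$, we let $\widehat W\supset W$ be the corresponding pullback of $\widehat B_i$. Note that
\begin{equation}\label{E:sumdeg}
\sum_{W\subset\widehat W}\deg W=\deg\widehat W,
\end{equation}
where the sum is over pullbacks of $B_i$.

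Such covers are a familiar tool for discretizing moduli; see \cite{HP}. We use them to transport functions up the tower.

\begin{lemma}\label{L:test}
There are $m$ and $C$, depending on the tower and on the discs $B_i$, with the following property. Let $u$ be continuous on $\CC$ and locally Lipschitz on $F$. Then for each $n$ there is a Lipschitz function $u_{m+n}$ such that
\begin{align*}
\|u_{m+n}-u\circ\pi_{m+n}\|_\infty&\le\max_{W\in\mathcal W_n}\osc_Wu,\\
E(u_{m+n})&\le C\int_F|\nabla u|^2+C\sum_{W\in\mathcal W_n}\deg W\,(\osc_Wu)^2 .
\end{align*}
\end{lemma}

\begin{proof}
Choose $m$ so that $B_0:=R^{-m}(V)$ and $B_1,\dots,B_N$ cover the sphere. Let $\chi_0,\dots,\chi_N$ be a smooth partition of unity subordinate to the sets $\pi_m^{-1}(B_i)$. For a pullback $W$ of $B_i$ with $i\geq1$, define $\chi_W$ from $\chi_i$ as in Lemma \ref{L:pull}, and choose $x_W\in W$. Writing $v:=u\circ\pi_{m+n}$, set
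$$u_{m+n}:=(\chi_0\circ G)\,v+\sum_{W\in\mathcal W_n}u(x_W)\,\chi_W .$$
The functions $\chi_0\circ G$ and $\chi_W$ add up to $1$, and $|u(x_W)-v|\le\osc_Wu$ on the support of $\chi_W$. This gives the first inequality.

Their gradients add up to zero, so
$$\nabla u_{m+n}=(\chi_0\circ G)\,\nabla v+\sum_{W\in\mathcal W_n}(u(x_W)-v)\,\nabla\chi_W .$$
At each point at most $N+1$ terms are non-zero. The map $\pi_{m+n}$ is conformal near the support of $\chi_0\circ G$, with values in $F$, and $E(\chi_W)\le C\deg W$. The second inequality follows.
\end{proof}

\section{Degrees of pullbacks}\label{S:degrees}

In this section $R$ is TCE. We first note that, for some $\eta>0$, every pullback $W$ of depth $n$ of a disc $B(y,\rho)$, with $y\in J$ and $\rho\le r_0$, satisfies
\begin{equation}\label{E:holder}
\diam W\le C\lambda^{-n}\rho^{\eta}.
\end{equation}
Indeed, let $m$ be the largest integer with $\Lambda^m\rho\le r_0$. Then $W$ lies in a pullback of depth $n+m$ of $B(R^my,r_0)$. In particular, $\diam W<\lambda^{-n}$ when $\rho$ is small.

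\begin{lemma}\label{L:area}
Let $y\in J$, and let $2\rho\le\hat\rho$ be small. Let $\widehat W$ be a pullback of $B(y,\hat\rho)$ of depth $n$ and degree $D$, and let $X:=\widehat W\cap R^{-n}(B(y,\rho))$. Then
$$|X|\le C(\rho/\hat\rho)^{2/D}\,|\widehat W|,$$
and each component $W$ of $X$ satisfies $(\diam W)^2\le CD\,|\widehat W|$.
\end{lemma}

\begin{proof}
Pulling back the potential of the annulus between the two discs gives a function $\varphi$ which equals $1$ on $X$, vanishes outside $\widehat W$, and has
$$E(\varphi)\le 2\pi D/\log(\hat\rho/\rho).$$
Since $\widehat W$ is small, we may work in a Euclidean chart. Carleman's inequality states that $E(\varphi)\ge4\pi/\log(|\widehat W|/|X|)$, which gives the first claim. For the second, integrate along the lines perpendicular to a diameter of $W$:
$$\diam W\le\int|\nabla\varphi|\le\big(E(\varphi)\,|\widehat W|\big)^{1/2}.\qedhere$$
\end{proof}

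The next estimate is in the spirit of the work of Przytycki and Rivera-Letelier on invariant densities \cite{PRL}. We need a localized form, and we give a direct proof. If $U$ is a disc or the sphere, set
$$T_n(U,\rho):=\sup_{y\in J}|U\cap R^{-n}(B(y,\rho))|.$$

\begin{proposition}\label{P:preimage}
There are $\tau>0$ and $C$ such that, for all $\rho>0$ and all discs $U$,
$$\sup_nT_n(\CC,\rho)\le C\rho^\tau,\qquad\limsup_{n\to\infty}T_n(U,\rho)\le C\rho^\tau|U|.$$
\end{proposition}

\begin{proof}
Let $\rho$ be small, and let $k_0:=\lceil2\log_\lambda(1/\rho)\rceil$. By \eqref{E:holder} and Lemma \ref{L:degree}, the pullbacks of $B(y,\sqrt\rho)$ of depth at most $k_0$ have degree bounded by a constant $D$, independent of $y$ and $\rho$. Set $\tau:=1/D$.

Let $\widehat W$ be a pullback of $B(y,\sqrt\rho)$ of depth $n$. There are two cases.
\begin{enumerate}
\item No $\widehat W_k$ with $k>k_0$ contains a critical point. Then $\deg\widehat W\le D$. By Lemma \ref{L:area}, the preimage of $B(y,\rho)$ occupies at most a fraction $C_1\rho^\tau$ of the area of $\widehat W$.
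\item Otherwise, $\widehat W\subset R^{-(n-k)}(B(c,\lambda^{-k}))$ for some critical point $c\in J$ and some $k_0<k\le n$.
\end{enumerate}
Denoting by $U_n$ the $\lambda^{-n}$-neighborhood of $U$, we obtain
\begin{equation}\label{E:rec}
T_n(U,\rho)\le C_1\rho^\tau|U_n|+(2d-2)\sum_{k_0<k\le n}T_{n-k}(U,\lambda^{-k}).
\end{equation}
Since $\lambda^{-k_0}\le\rho^2$, there is $\rho_0$ such that for $\rho\le\rho_0$ both \eqref{E:rec} and
$$(2d-2)\sum_{k>k_0}\lambda^{-k\tau}\le\tfrac12\rho^\tau$$
hold. For $\rho>\rho_0$ we use the trivial bound $T_n(U,\rho)\le|U|$.

First let $U=\CC$, and put $A:=\max(2C_1,\rho_0^{-\tau})\,|\CC|$. By induction on $n$, we get $T_n(\CC,\rho)\le A\rho^\tau$ for all $\rho$.

Now let $U$ be a disc, and put $a:=\sup_\rho\rho^{-\tau}\limsup_nT_n(U,\rho)$. Then $a\le A$. The bound for the sphere dominates the sum in \eqref{E:rec}, so we may take the upper limit term by term. This gives
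$$a\le\max\big(\rho_0^{-\tau}|U|,\ C_1|U|+a/2\big),$$
and hence $a\le C|U|$.
\end{proof}

\begin{proposition}\label{P:square}
There are $r>0$ and $K$ with the following property. Given $y\in J$, let $D_n$ be the function equal to $\deg\widehat W$ on each pullback $\widehat W$ of depth $n$ of $B(y,2r)$, and to zero elsewhere. Then for every continuous $\varphi\ge0$,
$$\limsup_{n\to\infty}\int\varphi\,D_n^2\le K\int\varphi .$$
\end{proposition}

\begin{proof}
By Lemma \ref{L:degree}, we can choose $r$ so small that pullbacks of $B(y,2r)$ of depth $k$ have degree at most $C\lambda^{k\tau/4}$.

Suppose that $\deg\widehat W>1$, and let $k\le n$ be the largest depth at which $\widehat W_k$ contains a critical point $c$. Then
$$\deg\widehat W=\deg\widehat W_k\le C\lambda^{k\tau/4},\qquad\widehat W\subset R^{-(n-k)}(B(c,\lambda^{-k})).$$
Therefore
$$\int_UD_n^2\le|U|+C\sum_{k=1}^n\lambda^{k\tau/2}\,T_{n-k}(U,\lambda^{-k}).$$
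By Proposition \ref{P:preimage}, the $k$-th term is at most $C\lambda^{-k\tau/2}$, and its upper limit as $n\to\infty$ is at most $C\lambda^{-k\tau/2}|U|$. So the measures with density $D_n^2$ have bounded mass, and each of their weak limits gives every open disc $U$ mass at most $K|U|$. Such a limit is bounded by $K$ times the area.
\end{proof}

\section{Convergence in the Collet--Eckmann case}

\begin{theorem}\label{T:tce}
Let $R$ be a TCE rational map which is not of type $(2,2,2,2)$. Then every tower over $R$ converges. In particular, if $R$ is a model for $f$, then uniformly on the sphere:
\begin{enumerate}
\item the conjugacies $H_n$ converge to the semiconjugacy $\pi$;
\item the rational maps $g_n$ and the coverings $f_n$ converge to $R$;
\item the homeomorphisms $h_n$ converge to the identity.
\end{enumerate}
\end{theorem}

We first show that all limits of $(\pi_n)$ are quasiconformal, and then that they are conformal. Let $r$ be as in Proposition \ref{P:square}, and choose the discs $B_i$ of radius $r$.

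\begin{lemma}\label{L:qc}
The sequence $(\pi_n)$ is equicontinuous. Its limit maps are $K'$-quasiconformal homeomorphisms, for a fixed $K'$, and they are conformal over $F$.
\end{lemma}

\begin{proof}
Let $u$ be a smooth function. By \eqref{E:sumdeg} and Lemma \ref{L:area}, for each pullback $\widehat W$ of depth $n$ of $\widehat B_i$ we have
$$\sum_{W\subset\widehat W}\deg W\,(\osc_Wu)^2\le C(\deg\widehat W)^2\int_{\widehat W}\big(|\nabla u|+o(1)\big)^2,$$
where $o(1)\to0$ uniformly as $n\to\infty$, and $C$ does not depend on $u$. Sum over $\widehat W$ and $i$, and apply Proposition \ref{P:square} and Lemma \ref{L:test}. We obtain functions $u_n$ with
\begin{equation}\label{E:energy}
\|u_n-u\circ\pi_n\|_\infty\to0,\qquad\limsup_nE(u_n)\le K'E(u),
\end{equation}
where $K'$ does not depend on $u$.

Suppose that $u=1$ near $A$ and $u=0$ near $A'$. A truncation of $u_n$, multiplied by a factor tending to $1$, is admissible for $\Capa_n(A,A')$. Hence
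$$\limsup_n\Capa_n(A,A')\le K'\Capa(A,A'),$$
and Lemma \ref{L:compact} applies.

Let $\pi_\infty$ be a limit map. The same truncation in \eqref{E:energy} gives $\Capa(\pi_\infty^{-1}A,\pi_\infty^{-1}A')\le K'\Capa(A,A')$ for all $A,A'$. This is the characterization of $K'$-quasiconformal maps by moduli of ring domains \cite[I.7]{LV}.
\end{proof}

The following lemma adapts the blow-up argument for invariant line fields (see \cite[Chapter 3]{Mc}) to line fields which need not be invariant.

\begin{lemma}\label{L:line}
Let $\mu$ be a Beltrami differential. Suppose that for every $n\ge 0$ there is a Beltrami differential $\mu_n$, vanishing on $F$ and with $\|\mu_n\|_\infty\le1$, such that $\mu=(R^n)^*\mu_n$. Then either $\mu=0$ almost everywhere, or $R$ is of type $(2,2,2,2)$.
\end{lemma}

\begin{proof}
Suppose that $\mu\ne0$. Apply Fatou's lemma to the sum of the functions $D_n$ associated to $y_1,\dots,y_N$. We find that for almost every $x\in J$ there are an index $i$ and infinitely many $n$ such that $R^n(x)\in B_i$ and the pullback $\widehat W\ni x$ of $\widehat B_i$ has bounded degree. Choose such an $x$ which is a Lebesgue point of $\mu$ with $\mu(x)\ne0$, and take a local coordinate in which $x=0$.

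Let $\rho_n\to0$ be a quarter of the conformal radius of $\widehat W$ at $x$. In uniformizing coordinates, $R^n:\widehat W\to\widehat B_i$ is a Blaschke product of bounded degree which sends the origin into a fixed compact set. Such maps have only non-constant limits. By Koebe's theorem, along a subsequence the maps $\xi_n(z):=R^n(\rho_nz)$ converge on $\DD$ to a non-constant map $\xi$.

Pass to a further subsequence along which $\mu_{n+j}$ has a weak-$*$ limit $\nu_j$, for every $j\ge0$. The coefficient of $(R^j\circ\xi_n)^*\mu_{n+j}$ is $\mu(\rho_nz)$, which tends to the constant $\mu(x)$ in $L^1(\DD)$. Hence
\begin{equation}\label{E:const}
(R^j\circ\xi)^*\nu_j=\mu(x)\,d\bar z/dz\qquad\text{almost everywhere on }\DD.
\end{equation}
Since $\nu_0$ vanishes on $F$, the open set $\xi(\DD)$ lies in $J$. Thus $J=\CC$, and $R^j\circ\xi$ is onto for all large $j$. We consider only such $j$.

Suppose that $R^j\circ\xi$ has local degree $e$ at a preimage of a point $y$. Its local deck transformation preserves the constant field \eqref{E:const}, so it has real derivative. Hence $e\le2$. Moreover, by \eqref{E:const}, we have $e=1$ exactly when $\nu_j$ agrees almost everywhere near $y$ with a continuous field. So $e=e_j(y)$ does not depend on the preimage. The set $S_j:=\{e_j=2\}$ has no accumulation points, so it is finite. By the chain rule,
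\begin{equation}\label{E:orb}
e_{j+m}(R^my)=\deg_y(R^m)\,e_j(y)\qquad\text{for all }m\ge1.
\end{equation}
The Riemann--Hurwitz formula gives $4-\#S_j=d^m(4-\#S_{j+m})$ for all $m$. Therefore $\#S_j=4$.

Take $m$ with $d^m>4$. By \eqref{E:orb}, every critical value of $R^m$ lies in $S_{j+m}$. Conversely, every point of $S_{j+m}$ is a critical value of $R^m$, since otherwise its $d^m$ preimages would all lie in $S_j$. So $S_j$ is independent of $j$ for large $j$. Now \eqref{E:orb} says that $R$ is a self-covering of an orbifold of signature $(2,2,2,2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tce}]
Let $\pi_{n_i}\to\psi^{-1}$. Given $m$, pass to a subsequence along which $\pi_{n_i-m}$ converges too, say to $\psi_m^{-1}$. Then
$$g_{n_i-m}\circ\dots\circ g_{n_i-1}\to\psi_m\circ R^m\circ\psi^{-1}$$
uniformly, so the limit is holomorphic. This means that the Beltrami coefficient of $\psi$ is the pullback by $R^m$ of that of $\psi_m$, which vanishes on $F$.

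By Lemma \ref{L:line}, the quasiconformal map $\psi$ is conformal. It fixes three points, so it is the identity. Hence $\pi_n\to\id$, and (1)--(3) follow from \eqref{E:conclusion}.
\end{proof}

\subsection{A criterion without a model}

Call a branched covering $f$ a \emph{Collet--Eckmann covering} if there are $r$, $D$ and $p$ such that:
\begin{itemize}
\item[(i)] the diameters of the pullbacks of depth $n$ of discs of radius $r$ tend to zero uniformly as $n\to\infty$;
\item[(ii)] for every $x$ there are times $n_1<n_2<\cdots$, with $n_j\le pj$, at which the pullback of $B(f^{n_j}x,r)$ containing $x$ has degree at most $D$.
\end{itemize}
This notion is invariant under topological conjugacy. A rational map satisfying (i) has empty Fatou set, and if it satisfies (ii) as well then it is TCE by \cite{PRS}.

\begin{theorem}\label{T:criterion}
Let $f$ be a Collet--Eckmann covering which is not of type $(2,2,2,2)$. The following are equivalent:
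\begin{enumerate}
\item $f$ is topologically conjugate to a rational map;
\item $(H_n)$ converges uniformly to a homeomorphism;
\item $(H_n)$ is relatively compact in the group of homeomorphisms of $\CC$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{T:tce} shows that (1) implies (2), and clearly (2) implies (3). Assume (3). Choose $n_i\to\infty$ such that $H_{n_i-k}\to\psi_k$ for every $k\ge0$. The $\psi_k$ lie in a compact set of homeomorphisms, and each $\psi_{k+m}\circ f^m\circ\psi_k^{-1}$ is rational. We claim that the maps $\psi_k\circ\psi_0^{-1}$ are uniformly quasiconformal.

Decrease $r$ so that all pullbacks are small and simply connected. Fix $x$ and a time $m$ as in (ii). Let $W(t)$ be the pullback of $B(f^mx,t)$ containing $x$, and let $\rho_k$ be the conformal radius of $\psi_kW(r)$ at $\psi_k(x)$. In uniformizing coordinates, the holomorphic map $\psi_kW(r)\to\psi_{k+m}B(f^mx,r)$ is a Blaschke product of degree at most $D$ fixing the origin.

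By compactness of the family $(\psi_k)$, the distortion bounds for such Blaschke products, and Koebe's theorem, we have for $t\le r/2$
$$B\big(\psi_k(x),a(t)\rho_k\big)\subset\psi_kW(t)\subset B\big(\psi_k(x),b(t)\rho_k\big).$$
Here $a(t)>0$ and $b(t)<\infty$ do not depend on $x$, $m$ or $k$, and $b(t)\to0$ as $t\to0$.

Fix $t$ with $b(t)<a(r/2)$. The circle of radius $b(t)\rho_0$ about $\psi_0(x)$ lies in $\psi_0(W(r/2)\setminus W(t))$. So its image under $\psi_k\circ\psi_0^{-1}$ lies between the circles of radii $a(t)\rho_k$ and $b(r/2)\rho_k$ about $\psi_k(x)$. As $m\to\infty$ we have $\rho_0\to0$. Thus the lower limit of the circular dilatation is uniformly bounded at every point, and the claim follows from the theorem of Heinonen and Koskela \cite{HK}.

Finally,
$$\psi_0\circ f^m\circ\psi_0^{-1}=(\psi_0\circ\psi_m^{-1})\circ(\psi_m\circ f^m\circ\psi_0^{-1})$$
is quasiregular, with dilatation bounded independently of $m$. By a theorem of Sullivan \cite{Su}, a uniformly quasiregular map of the sphere is conjugate to a rational map.
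\end{proof}

\section{Convergence in the quadratic case}

\begin{theorem}\label{T:yoccoz}
Every tower over a Yoccoz polynomial $R$ converges. In particular, if $R$ is a model for $f$, then statements (1)--(3) of Theorem \ref{T:tce} hold.
\end{theorem}

If the critical point is not recurrent, then $R$ is TCE \cite{CJY} and Theorem \ref{T:tce} applies. So let $R(z)=z^2+c$ with $0$ recurrent, and let $\alpha$ be the dividing fixed point. We use Yoccoz's results on the puzzle (see \cite{Hu}, \cite{Mil-lc}) and a theorem of Kahn \cite{Ka}, in the following form.

\begin{itemize}
\item[(Y1)] The Julia set is a dendrite, and the puzzle pieces containing any given point of $J$ shrink to that point.
\item[(Y2)] Let $Y_k$ be the open critical piece of depth $k$. There are depths $k_0<k_1<\cdots$ such that $\overline Y_{k_0+1}\subset Y_{k_0}$, the pieces $Y_{k_i}$ and $Y_{k_i+1}$ are pullbacks of $Y_{k_0}$ and $Y_{k_0+1}$ of depth $k_i-k_0$, and $\sum_i1/\deg Y_{k_i}=\infty$.
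\item[(K)] Every homeomorphism of the sphere which is conformal outside $J$ is a M\"obius map.
\end{itemize}

Statement (Y2) is the divergence of the sum of the moduli of the descendants of a non-degenerate critical annulus.

By (K), it is enough to verify the two hypotheses of Lemma \ref{L:compact}. The estimates of Section \ref{S:degrees} are no longer available. Instead we use test functions whose oscillation on pullbacks decays exponentially. They come from measures on Cantor sets of cut points; such sets also play a role in \cite{Ka}, and in the work of Lin and Rohde on conformal welding of dendrites.

\begin{lemma}\label{L:arc}
There is an arc $L_0\subset J$ such that every arc in $J$ has a subarc which some iterate of $R$ maps homeomorphically onto $L_0$. Moreover, $R$ has shrinking.
\end{lemma}

\begin{proof}
The $q$ branches of $J$ at $\alpha$ are permuted cyclically, and two arcs issuing from $\alpha$ into the same branch share an initial segment. Hence there is a short arc $L_0$ issuing from $\alpha$ such that one of $L_0$ and $R^q(L_0)$ contains the other. Since $\alpha$ is repelling, $R^q(L_0)\supset L_0$, and the local inverse of $R^q$ contracts $L_0$ into itself, towards $\alpha$.

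By (Y1), every arc contains an iterated preimage of $\alpha$. A short subarc starting at that point is mapped homeomorphically onto an initial segment of $L_0$. A still shorter one is mapped homeomorphically onto $L_0$.

Let $\epsilon:=\frac12\diam L_0$. Every non-degenerate continuum in $J$ contains an arc. Hence no non-degenerate continuum in $J$ has all its forward images of diameter at most $\epsilon$.

Suppose that arbitrarily small discs centered on $J$ have pullbacks of diameter greater than $\epsilon$, and for each disc take such a pullback of least depth. These depths tend to infinity. The image under $R$ of a Hausdorff limit of these pullbacks is then a continuum of the excluded kind. So for some $r_0$, all pullbacks of the discs $B(y,r_0)$, $y\in J$, have diameter at most $\epsilon$. If their diameters did not tend to zero with the depth, a Hausdorff limit would again be a continuum of the excluded kind.
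\end{proof}

Let $\Phi$ be the B\"ottcher coordinate. For $t\in\mathbb R/\mathbb Z$ and $s\ge0$, put
$$\Gamma(t,s):=\Phi^{-1}(e^{2\pi(s+it)}),$$
extended continuously to $s=0$, and let $\gamma(t):=\Gamma(t,0)$. We have $R(\Gamma(t,s))=\Gamma(2t,2s)$.

\begin{lemma}\label{L:bv}
For any two distinct points $x,y\in J$, there is a continuous function $u$ on $J$ with $u(x)\ne u(y)$, such that $b:=u\circ\gamma$ is H\"older continuous and has bounded variation.
\end{lemma}

\begin{proof}
By Lemma \ref{L:arc}, the arc $L_0$ contains two disjoint subarcs which some iterate maps homeomorphically onto $L_0$. After passing to smaller subarcs, we may use the same iterate $R^m$ for both. Consequently, for some $m_0$, the arc $[x,y]\subset J$ contains a nested family of arcs, with $2^k$ disjoint arcs in generation $k$, each mapped onto $L_0$ by $R^{m_0+km}$.

Let $\sigma$ be the probability measure which gives mass $2^{-k}$ to each arc of generation $k$. Let $p:J\to[x,y]$ be the canonical retraction of the dendrite, and define $u(z):=\sigma([x,p(z)])$. Then $u$ is continuous, $u(x)=0$ and $u(y)=1$.

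For $0\le a<1$, the set $\{u>a\}$ is a component of the complement of a point in $J$. So $\{b>a\}$ is an interval, and $b$ has total variation $2$.

Let $I$ be an interval with $\osc_Ib>2\cdot2^{-k}$. The continuum $\gamma(I)$ contains the arc $p(\gamma(I))$, which contains an arc of generation $k$. Hence $\gamma(2^{m_0+km}I)\supset L_0$, and the length of $I$ is at least $C^{-1}2^{-km}$. Thus $b$ is H\"older continuous with exponent $1/m$.
\end{proof}

Call a continuous function $u$ on $\CC$ \emph{tame} if there are Lipschitz functions $u_n$ of bounded energy with $\|u_n-u\circ\pi_n\|_\infty\to0$.

\begin{lemma}\label{L:tame}
Each function $u$ given by Lemma \ref{L:bv} has a tame extension to $\CC$.
\end{lemma}

\begin{proof}
Let $\beta$ be the H\"older exponent of $b$. For $0<s\le1/2$, define $u(\Gamma(t,s))$ to be the average of $b$ over $[t-s,t+s]$. For $s\ge1/2$, let it be the average of $b$ over the circle. The resulting function is continuous on $\CC$ and locally Lipschitz on $F$.

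Let $\omega(t,s)$ be the oscillation of $b$ on $[t-s,t+s]$. Then $\omega\le Cs^\beta$ and $\int\omega\,dt\le Cs$. In the conformal coordinates $(t,s)$ we have $|\nabla u|\le C\omega/s$. Hence
$$\int_F|\nabla u|^2\le C\int_0^{1/2}s^{\beta-1}\,ds<\infty .$$

By Lemma \ref{L:degree}, we can choose the radius $r$ of the discs $B_i$ so that $\deg\widehat W\le C2^{\beta n/4}$ for all pullbacks of depth $n$ of the $\widehat B_i$. We also require that the $B_i$ lie in the image of $\{s\le1\}$.

Divide $\{0\le s\le1\}$ into $N_0=4^\ell$ closed squares of side $2^{-\ell}$, with $\ell$ so large that their images under $\Gamma$ have diameter less than $r$. Call these images \emph{cells of level $0$}. The \emph{cells of level $n$} are the images of the squares of the grid of side $2^{-\ell-n}$ in $\{0\le s\le2^{-n}\}$. Each of them is mapped by $R^n$ onto a cell of level $0$.

On a cell $Z$ of level $n$, the oscillation $\omega_Z$ of $u$ is at most that of $b$ on an interval of length $3\cdot2^{-n}$. These intervals have bounded overlap. Therefore
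$$\max_Z\omega_Z\le C2^{-\beta n},\qquad\sum_Z\omega_Z\le C .$$

Let $W\in\mathcal W_n$. It is covered by cells of level $n$, and each cell which meets $W$ lies in $\widehat W$. Since $W$ is connected, $\osc_Wu\le\sum_{Z\subset\widehat W}\omega_Z$. Counting the preimages of a point in each cell of level $0$, we see that $\widehat W$ contains at most $N_0\deg\widehat W$ cells of level $n$. By \eqref{E:sumdeg} and the Cauchy--Schwarz inequality,
$$\sum_{W\subset\widehat W}\deg W\,(\osc_Wu)^2\le N_0(\deg\widehat W)^2\sum_{Z\subset\widehat W}\omega_Z^2 .$$
The sum of the right-hand sides over all $\widehat W$ is at most $C2^{\beta n/2}2^{-\beta n}$. Lemma \ref{L:test} now shows that $u$ is tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:yoccoz}]
We verify hypothesis (a) of Lemma \ref{L:compact}. The tame functions form an algebra which contains the constants. It contains the smooth functions with compact support in $F$, by Lemma \ref{L:pull}(2). Together with Lemmas \ref{L:bv} and \ref{L:tame}, this shows that it separates points, so it is dense by the Stone--Weierstrass theorem. Given $A$ and $A'$, choose a tame $u$ with $u>2$ on $A$ and $u<-1$ on $A'$. Truncating $u_n$ gives a bound on $\Capa_n(A,A')$.

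Hypothesis (b) holds for discs centered in $F$, by Lemma \ref{L:pull}(2). Let $x\in J$. We claim that there are domains $B\Subset\widehat B$ with pullbacks $W^i\Subset\widehat W^i$ which contain $x$, shrink to $x$, and satisfy
$$\widehat W^{i+1}\subset W^i,\qquad\sum_i1/\deg\widehat W^i=\infty .$$
There are two cases.
\begin{enumerate}
\item The orbit of $x$ stays away from $0$. Take two small concentric discs around an accumulation point of the orbit. By shrinking, their pullbacks along the orbit have degree one, and a subsequence of them is nested.

\item The orbit of $x$ accumulates at $0$. Take $B=Y_{k_0+1}$ and $\widehat B=Y_{k_0}$. Let $m_i$ be the time of first entry of $x$ into $Y_{k_i+1}$, and pull back $Y_{k_i+1}$ and $Y_{k_i}$ along the orbit to $x$. None of the pullbacks of $Y_{k_i}$ of positive depth along this orbit contains $0$, since it would then lie in $Y_{k_i+1}$. So $\deg\widehat W^i=\deg Y_{k_i}$. The depths $k_i+m_i$ increase strictly, so the pieces are nested. The claim follows from (Y1) and (Y2).
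\end{enumerate}

Write $d_i:=\deg\widehat W^i$. By (a) and Lemma \ref{L:pull}(1), for all large $n$ there is a function $\varphi_i$, equal to $1$ on $\pi_n^{-1}(W^i)$ and supported in $\pi_n^{-1}(\widehat W^i)$, with $E(\varphi_i)\le Cd_i$. Here $C$ does not depend on $i$.

The gradients of these functions live on disjoint sets. Take a convex combination of $\varphi_j,\dots,\varphi_k$ with weights proportional to $1/d_i$. It equals $1$ on $\pi_n^{-1}(W^k)$, is supported in $\pi_n^{-1}(\widehat W^j)$, and has energy at most $C/\sum_{i=j}^k d_i^{-1}$. Choosing first $j$ and then $k$ large proves (b).

By Lemma \ref{L:compact} and (K), every limit of $(\pi_n)$ is a M\"obius map fixing three points. Hence $\pi_n\to\id$.
\end{proof}

\section{Examples and counterexamples}\label{S:examples}

\subsection{Latt\`es maps}

Let $R$ be of type $(2,2,2,2)$. There is a quadratic differential $q$ with $R^*q=a^2q$ for some $a\in\mathbb C^*$. Let $\psi$ be the normalized quasiconformal map with Beltrami coefficient $\mu=\frac12\bar q/|q|$, and let $f:=\psi\circ R\circ\psi^{-1}$ and $\pi:=\psi^{-1}$. Then $\pi_n^{-1}$ has Beltrami coefficient $(\bar a/a)^n\mu$, so no subsequence of $(\pi_n)$ tends to the identity. Thus Theorem \ref{T:tce} fails for every map of this type. For matings, divergence of this kind was found by Ch\'eritat and Jung; see the introduction of \cite{Ju2}.

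\subsection{Attracting cycles}

Some hypothesis at the attracting cycles is needed. A non-zero attracting multiplier can be changed by a quasiconformal deformation, and the deformed map is a different fixed point of $\Theta$. If the critical orbits in the Fatou set are finite, however, conformality can be dropped.

\begin{proposition}\label{P:super}
Let $R$ be as in Theorem \ref{T:tce} or Theorem \ref{T:yoccoz}, and suppose that every critical point in $F$ has finite orbit. Let $\pi$ be a monotone map with $\pi\circ f=R\circ\pi$ which is injective over a neighborhood of the attracting cycles. Choose the base points in $\pi^{-1}(J)$. Then $g_n\to R$, and $H_n\to\pi$ uniformly on $\pi^{-1}(J)$.
\end{proposition}

\begin{proof}
Take small discs around the attracting periodic points which contain no other postcritical point. There is a homeomorphism $\sigma_0$, supported in these discs and fixing their centers, such that $\sigma_0\circ\pi$ is conformal over a neighborhood of the centers.

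By Alexander's trick, $\sigma_0$ is isotopic to the identity relative to $J$ and the postcritical set. Lifting the isotopy repeatedly gives homeomorphisms $\sigma_n$, equal to the identity on $J$, with $\sigma_n\circ R=R\circ\sigma_{n+1}$. The maps $g_n$ and $\sigma_n\circ\pi\circ H_n^{-1}$ form a tower over $R$, and this tower converges. Both conclusions follow.
\end{proof}

\subsection{Matings}

Let $f$ be the formal mating of two polynomials with connected and locally connected Julia sets. A conformal mating $R$ comes with a monotone semiconjugacy $\pi$ from $f$ to $R$, whose fibers are the ray equivalence classes and which is injective over the Fatou set of $R$. Proposition \ref{P:super} therefore applies to Milnor's motivating example.

\begin{corollary}\label{C:mating}
Suppose that two polynomials have a conformal mating $R$ which is TCE and not of type $(2,2,2,2)$, and that every critical point in the Fatou set of $R$ has finite orbit. Then the tower algorithm, started at their formal mating with base points in $\pi^{-1}(J)$, satisfies $g_n\to R$. If both Julia sets are dendrites, then also $H_n\to\pi$ uniformly on the sphere.
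\end{corollary}

\appendix
\section{Relation with the spider algorithm}

The spider algorithm of Hubbard and Schleicher \cite{HS} computes the quadratic polynomial associated to a rational angle. It makes sense, with infinitely many legs, for any angle $\theta$ which is not periodic under doubling.

Start with the \emph{legs}
$$\ell_{0,j}:=\{te^{2\pi i2^j\theta}:t\ge1\},\qquad j\ge0.$$
Given the legs $\ell_{n,j}$, let $c_n$ be the finite endpoint of $\ell_{n,0}$, and let $g_n(z):=z^2+c_n$. Define $\ell_{n+1,j}$ to be the component of $g_n^{-1}(\ell_{n,j+1})$ which tends to infinity in the direction $2^j\theta$. Legs with different directions remain disjoint, so the construction never stops.

\begin{theorem}
Let $R(z)=z^2+c$ be TCE or a Yoccoz polynomial, and suppose that the external ray of angle $\theta$ lands at $c\in J$. Then $c_n\to c$. In particular, $(c_n)$ converges for all $\theta$ outside a set of Hausdorff dimension zero.
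\end{theorem}

\begin{proof}
The Julia set is a dendrite. Define $\pi_0:=\Phi^{-1}$ outside $\overline\DD$. Extend it to $\overline\DD$ by sending the convex hull of the set $\{e^{2\pi it}:\gamma(t)=z\}$ to $z$, for each $z\in J$. This is the pinched disc description of $J$ \cite{Do}, and $\pi_0$ is monotone.

We construct monotone maps $\pi_n$, of the form $z+O(1/z)$ near infinity, which send $\ell_{n,j}$ onto the closed external ray of angle $2^j\theta$ and its endpoint to the landing point. Given $\pi_n$, we have $\pi_n(c_n)=c$. The zero set of $\pi_n\circ g_n-c$ is the preimage under $g_n$ of the full continuum $\pi_n^{-1}(c)$, which contains the critical value $c_n$. So this zero set is a full continuum. The function has winding number two around it, and hence has a continuous square root $\pi_{n+1}$ which is asymptotic to $z$.

Every other fiber of $\pi_n$ has two preimage components under $g_n$, and the odd function $\pi_{n+1}$ takes opposite constant values on them. So $\pi_{n+1}$ is monotone. It has the required form and the required action on the legs, and $\pi_n\circ g_n=R\circ\pi_{n+1}$.

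Choose affine maps $A_n$ such that $\pi_n\circ A_n$ fixes $0$, $1$ and $\infty$. The maps $\pi_n\circ A_n$ and $A_n^{-1}\circ g_n\circ A_{n+1}$ form a tower over $R$, so $\pi_n\circ A_n\to\id$. Comparing Laurent expansions at infinity, we get $A_n\to\id$. Hence $g_n\to R$, that is, $c_n\to c$.

By a theorem of Smirnov \cite{Sm}, every angle outside a set of Hausdorff dimension zero is an external angle of the critical value of a Collet--Eckmann quadratic polynomial. This proves the last statement.
\end{proof}

\begin{thebibliography}{99}

\bibitem[As]{As}
M. Aspenberg, \emph{The Collet--Eckmann condition for rational functions on the Riemann sphere}, Math. Z. 273 (2013), 935--980.

\bibitem[CJY]{CJY}
L. Carleson, P. Jones and J.-C. Yoccoz, \emph{Julia and John}, Bol. Soc. Brasil. Mat. 25 (1994), 1--30.

\bibitem[CT]{CT}
G. Cui and Tan Lei, \emph{A characterization of hyperbolic rational maps}, Invent. Math. 183 (2011), 451--516.

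\bibitem[Do]{Do}
A. Douady, \emph{Descriptions of compact sets in $\mathbb C$}, in \emph{Topological Methods in Modern Mathematics}, Publish or Perish, 1993, 429--465.

\bibitem[DH]{DH}
A. Douady and J. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993), 263--297.

\bibitem[HP]{HP}
P. Ha\"issinsky and K. Pilgrim, \emph{Coarse expanding conformal dynamics}, Ast\'erisque 325 (2009).

\bibitem[HK]{HK}
J. Heinonen and P. Koskela, \emph{Definitions of quasiconformality}, Invent. Math. 120 (1995), 61--79.

\bibitem[Hu]{Hu}
J. Hubbard, \emph{Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in \emph{Topological Methods in Modern Mathematics}, Publish or Perish, 1993, 467--511.

\bibitem[HS]{HS}
J. Hubbard and D. Schleicher, \emph{The spider algorithm}, Proc. Sympos. Appl. Math. 49 (1994), 155--180.

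\bibitem[Ju1]{Ju}
W. Jung, \emph{The Thurston algorithm for quadratic matings}, preprint, 2017.

\bibitem[Ju2]{Ju2}
W. Jung, \emph{Quadratic matings and ray connections}, \url{arXiv:1707.00630}.

\bibitem[Ka]{Ka}
J. Kahn, \emph{Holomorphic removability of Julia sets}, \url{arXiv:math/9812164}.

\bibitem[LV]{LV}
O. Lehto and K. Virtanen, \emph{Quasiconformal mappings in the plane}, second edition, Springer, 1973.

\bibitem[Mc]{Mc}
C. McMullen, \emph{Complex dynamics and renormalization}, Ann. of Math. Studies 135, Princeton University Press, 1994.

\bibitem[Mi1]{Mil}
J. Milnor, \emph{Thurston's algorithm without critical finiteness}, in \emph{Problems in holomorphic dynamics}, eds. B. Bielefeld and M. Lyubich, \url{arXiv:math/9205209}.

\bibitem[Mi2]{Mil-lc}
J. Milnor, \emph{Local connectivity of Julia sets: expository lectures}, in \emph{The Mandelbrot Set, Theme and Variations}, Cambridge University Press, 2000, 67--116.

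\bibitem[Pr]{Pr}
F. Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. 119 (1993), 309--317.

\bibitem[PRL]{PRL}
F. Przytycki and J. Rivera-Letelier, \emph{Statistical properties of topological Collet--Eckmann maps}, Ann. Sci. \'Ec. Norm. Sup. 40 (2007), 135--178.

\bibitem[PRS]{PRS}
F. Przytycki, J. Rivera-Letelier and S. Smirnov, \emph{Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps}, Invent. Math. 151 (2003), 29--63.

\bibitem[PR]{PR}
F. Przytycki and S. Rohde, \emph{Rigidity of holomorphic Collet--Eckmann repellers}, Ark. Mat. 37 (1999), 357--371.

\bibitem[RL]{RL}
J. Rivera-Letelier, \emph{On the continuity of Hausdorff dimension of Julia sets and similarity between the Mandelbrot set and Julia sets}, Fund. Math. 170 (2001), 287--317.

\bibitem[SW]{SW}
W. Shen and Y. Wang, \emph{Primitive tuning via quasiconformal surgery}, \url{arXiv:2010.05199}.

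\bibitem[Sm]{Sm}
S. Smirnov, \emph{Symbolic dynamics and Collet--Eckmann conditions}, Internat. Math. Res. Notices (2000), no. 7, 333--351.

\bibitem[Su]{Su}
D. Sullivan, \emph{Conformal dynamical systems}, in \emph{Geometric Dynamics}, Lecture Notes in Math. 1007, Springer, 1983, 725--752.

\bibitem[Ti]{Ti}
G. Tiozzo, \emph{Metrics on trees I. The tower algorithm for interval maps}, \url{arXiv:2112.02398}.

\bibitem[ZJ]{ZJ}
G. Zhang and Y. Jiang, \emph{Combinatorial characterization of sub-hyperbolic rational maps}, Adv. Math. 221 (2009), 1990--2018.

\end{thebibliography}
\end{document}
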